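\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf The generalised sine kernel at the critical point:\\[4pt] several intervals and non-monotone phases}

\vspace{20pt}
{\bf Abstract}

\vspace{8pt}
\parbox{13cm}{\small We obtain the large-distance asymptotics, constant term included, of the Fredholm determinant of the critical generalised sine kernel on any finite union of intervals. The phase is only assumed to be H\"older continuous with exponent above $1/2$, and monotonicity is replaced by a weaker condition which, on one interval, is also necessary. For the pure sine kernel this proves the formula conjectured by Fahs and Krasovsky for an arbitrary number of gaps. On one interval we also find the two leading terms for every real Lipschitz phase. The proofs rest on an exact factorisation of the determinant.}
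\end{center}

\section*{Introduction}

The probability that a long stretch of a free fermion system contains no particle is a Fredholm determinant of the sine kernel. For interacting integrable models, the study of the analogous correlator, the emptiness formation probability, leads to the same determinant with the linear phase replaced by a functional parameter \cite{GIK}. It is therefore desirable to know its large-distance behaviour for as wide a class of phases and supports as possible.

Let $E$ be the union of the intervals $E_j=[a_j,b_j]$, with $a_1<b_1<\dots<a_n<b_n$. We consider the operator $V$ on $L^2(E)$ with kernel
\begin{equation}
V(\lambda,\mu)=-\frac{\sin\frac12\big(\phi(\lambda)-\phi(\mu)\big)}{\pi(\lambda-\mu)},\qquad \phi=mp-ig,\qquad m\to+\infty .
\end{equation}
Throughout the paper,
\begin{itemize}
\item $p$ is real valued and $g$ is complex valued;
\item $p$ and $g$ belong to the H\"older class $C^\alpha(E)$, with $\frac12<\alpha\le1$ ($\alpha=1$ means Lipschitz).
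\end{itemize}
Then $V$ is Hilbert--Schmidt, and we set
\[
\tau(\phi)=\det[I+V]:={\det}_2[I+V]\,\exp\Big\{-\frac1{2\pi}\sum_j\big(\phi(b_j)-\phi(a_j)\big)\Big\}.
\]
This is continuous on $C^\alpha(E)$, and is the usual Fredholm determinant when $\phi$ is smooth.

For the pure sine kernel on $E=[-1,1]$, Dyson's formula
\begin{equation}\label{dyson}
\ln\tau(2s\lambda)=-\frac{s^2}2-\frac14\ln s+c_0+O(s^{-1}),\qquad c_0=\frac{\ln2}{12}+3\zeta'(-1),
\end{equation}
was proved in \cite{Kr,Eh2,DIKZ}. Gharakhloo, Its and Kozlowski \cite{GIK} extended it to holomorphic $p,g$ with $p'>0$, on one interval. On several intervals, the pure sine kernel was studied by Widom \cite{W} and by Deift, Its and Zhou \cite{DIZ}. The latter found the theta-function oscillations, but left the coefficient of $\ln s$ implicit and the constant undetermined. Fahs and Krasovsky \cite{FK} computed both for $n=2$ and proposed, in a footnote, a formula for all $n$. To our knowledge it has remained open for $n\geq3$; see the discussion in \cite{XZZ}.

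We prove three results.
\begin{itemize}
\item Theorem \ref{main} gives the asymptotics of $\det[I+V]$, with the constant, for every $n$. It requires no analyticity, and $p'>0$ is replaced by the weaker condition (H) of Section \ref{sech}. For $n=1$, condition (H) is necessary (Corollary \ref{sharp}).
\item Corollary \ref{sine} is the Fahs--Krasovsky formula for all $n$, with no Diophantine condition on the endpoints.
\item Theorem \ref{general} gives, for $n=1$, the terms of order $m^2$ and $m$ for \emph{every} real Lipschitz phase. The leading one is the squared $H^{1/2}$ distance from $p$ to the cone of non-increasing functions.
\end{itemize}
When (H) fails we do not, in general, obtain the logarithmic and constant terms, and that case is treated for one interval only.

The main tool is an exact factorisation (Theorem \ref{exact}), which splits off the whole Gaussian factor of the determinant. It is akin to the Geronimo--Case--Borodin--Okounkov formula \cite{GC,BO}, and its proof uses the Toeplitz plus Hankel calculus of Basor and Ehrhardt \cite{BE}, which also underlies \cite{Eh2}. The idea of fixing the constant by separating the intervals comes from \cite{FK}. Here the freedom in the phase lets us separate them while keeping all the local data fixed, so that no degenerate regime has to be analysed.

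Section 1 solves the Riemann--Hilbert problem asymptotically, without local parametrices. Section 2 evaluates the determinant. Section 3 deals with arbitrary real phases. The appendix collects what we need on theta functions.

\section{Asymptotic resolution of the Riemann--Hilbert problem}

We fix disjoint closed discs $D_j$, concentric with $E_j$ and containing $E_j$ in their interior. Their counterclockwise boundaries are $\Gamma_j$, and $\Gamma=\cup\Gamma_j$. The subscripts $\pm$ denote boundary values from above and below, and $\sigma_2,\sigma_3$ are Pauli matrices.

\subsection{The kernel and initial Riemann--Hilbert problem}

Let $w=e^{i\phi}$. Then $V(\lambda,\mu)=\bs E_L^T(\lambda)\bs E_R(\mu)/(\lambda-\mu)$, where
\[
\bs E_L^T=\big(-w^{-1/2},\,w^{1/2}\big),\qquad \bs E_R=-\frac1{2\pi i}\big(w^{1/2},\,w^{-1/2}\big)^T .
\]
Suppose that $\tau(\phi)\neq0$ and put $\bs f_{L}=(I+V)^{-1}\bs E_{L}$, $\bs f_{R}=(I+V)^{-1}\bs E_{R}$. By the theory of integrable operators \cite{IIKS,DIZ},
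\[
\chi(z)=I_2-\int_E\frac{\bs f_R\bs E_L^T(\mu)}{\mu-z}\dd\mu,\qquad
\chi^{-1}(z)=I_2+\int_E\frac{\bs E_R\bs f_L^T(\mu)}{\mu-z}\dd\mu
\]
are mutually inverse, have determinant one, and have $L^2$ boundary values with
\[
\chi_-=\chi_+\begin{pmatrix}2&-w\\ w^{-1}&0\end{pmatrix}\quad\text{on }E .
\]
Partial fractions give $(I+V)\big[\bs f_L^T/(\cdot-z')\big]=\bs E_L^T\chi^{-1}(z')/(\cdot-z')$. Therefore
\begin{equation}\label{key}
\mathcal K(z,z'):=\int_E\frac{\bs E_R(\lambda)}{\lambda-z}\Big[(I+V)^{-1}\frac{\bs E_L^T}{\cdot-z'}\Big](\lambda)\,\dd\lambda=\frac{\chi^{-1}(z)\chi(z')-I_2}{z-z'} .
\end{equation}

\subsection{The first transformation: $h$-function}\label{sech}

Let $q(z)=\prod_j\sqrt{(z-a_j)(z-b_j)}\sim z^n$, with cuts on $E$. We identify $\omega\in\C^n$ with the function equal to $\omega_j$ on $E_j$. There is a unique $\omega=\omega[\phi]$ such that $\int_E(\phi-\omega)s^k\,\dd s/q_+=0$ for $0\le k<n$. Indeed, a non-zero real polynomial of degree less than $n$ cannot change sign in every $E_j$. The function
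\[
h(z)=-\frac{q(z)}{2\pi}\int_E\frac{\phi(s)-\omega(s)}{q_+(s)(s-z)}\dd s
\]
is bounded, vanishes at infinity and satisfies $i(h_++h_-)=\phi-\omega$ on $E$. These properties determine $h$ and $\omega$. Put $F=F[\phi]=h_--h_+$ on $E$ and $F=0$ on $\R\setminus E$. Then $F$ is linear in $\phi$, real when $\phi$ is real, and
\begin{equation}\label{hilb}
h=\sum_jh_j,\qquad h_j(z)=\frac1{2\pi i}\int_{E_j}\frac{F(s)}{z-s}\dd s,\qquad
\phi(\lambda)=\omega_j+\frac1\pi\,\mathrm{p.v.}\!\int_E\frac{F(s)}{\lambda-s}\dd s\quad\text{on }E_j .
\end{equation}
Thus $F_j=F1_{E_j}$ is the function attached to the single interval $E_j$ and the phase $\phi_j$ defined by
\begin{equation}\label{local}
\phi=\omega_j+\phi_j+2i\sum_{k\neq j}h_k\quad\text{on }E_j .
\end{equation}
On one interval the formula for $h$ gives, as in \cite{GIK},
\begin{equation}\label{u}
F=u[\phi]\sqrt{(\lambda-a_j)(b_j-\lambda)},\qquad
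u[\phi](\lambda)=\frac1\pi\int_{E_j}\frac{\phi_j(\lambda)-\phi_j(s)}{\lambda-s}\frac{\dd s}{\sqrt{(s-a_j)(b_j-s)}},\qquad\lambda\in E_j .
\end{equation}
We write $u=u[p]$. Our hypothesis is
\begin{equation}
u>0\ \text{ almost everywhere on $E$ and at the $2n$ endpoints.}\tag{H}
\end{equation}

\begin{lemma}\label{lemu}
\begin{itemize}
\item[(a)] The map $\phi\mapsto u[\phi]$ is bounded from $C^\alpha(E)$ to $C(E)$. At each endpoint $c$ one has $u[\phi](\lambda)-u[\phi](c)=O(|\lambda-c|^{\alpha-1/2})$.
\item[(b)] If $\phi$ is real and non-decreasing on each component of $\{F<0\}$, then $F\geq0$.
\item[(c)] If $p$ is non-decreasing on every $E_j$ and non-constant on one of them, then $u>0$ on $E$.
\end{itemize}
\end{lemma}

\Proof (a) The integrand in \eqref{u} is bounded in $L^r$ for some $r>1$, uniformly in $\lambda$, because $\alpha>1/2$. This gives boundedness and continuity. Let $\delta=|\lambda-c|$ and $t=|s-c|$. The difference of the quotients in \eqref{u} at $\lambda$ and at $c$ is $O(|t-\delta|^{\alpha-1}+t^{\alpha-1})$ for $t\le2\delta$, and $O(\delta^\alpha t^{-1}+\delta t^{\alpha-2})$ for $t>2\delta$. Integrate against $t^{-1/2}\dd t$.

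(b) Suppose that $\min F<0$, and let $F_\eps,\phi_\eps$ be mollifications. For small $\eps$, a minimum point $\lambda$ of $F_\eps$ lies in $\{F<0\}$ together with its $2\eps$-neighbourhood, so $\phi_\eps'(\lambda)\ge0$. But \eqref{hilb} gives
$\phi_\eps'(\lambda)=\frac1\pi\int_\R\big(F_\eps(\lambda)-F_\eps(s)\big)(\lambda-s)^{-2}\dd s<0$.

(c) By (b), $F[p]\geq0$. So the phases $p_j$ of \eqref{local} are non-decreasing, and $p_j$ is strictly increasing if $F[p]\not\equiv0$ on another interval. Hence no $p_j$ is constant, and \eqref{u} is positive. \qed

We define a quadratic form, with associated bilinear form $Q(\phi,\psi)$, by
\begin{equation}\label{Q}
Q(\phi)=\frac1{8\pi^2}\iint_{\R^2}\Big(\frac{F(\lambda)-F(\mu)}{\lambda-\mu}\Big)^2\dd\lambda\dd\mu
=\sum_jQ(\phi_j)-\frac1{2\pi^2}\sum_{j<k}\iint\frac{F_j(\lambda)F_k(\mu)}{(\lambda-\mu)^2}\dd\lambda\dd\mu .
\end{equation}
By \eqref{hilb}, $\psi'=(-\partial^2)^{1/2}F[\psi]$ inside $E$. Consequently
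\begin{equation}\label{Q2}
Q(\phi,\psi)=\frac1{4\pi}\int_EF[\phi]\,\dd\psi\qquad\text{for Lipschitz }\psi .
\end{equation}
If $E=[-1,1]$ and $\phi(\cos\vartheta)=\sum\hat\phi_k\cos k\vartheta$, then
\begin{equation}\label{cheb}
F(\cos\vartheta)=\sum_{k\ge1}\hat\phi_k\sin k\vartheta\quad(0\le\vartheta\le\pi),\qquad Q(\phi)=\frac18\sum_{k\geq1}k\hat\phi_k^2 .
\end{equation}
In particular $Q$ is finite and continuous on $C^\alpha(E)$. It is infinite for some functions of class $C^{1/2}$, so the restriction on $\alpha$ cannot be relaxed.

Finally, $\Xi=\chi e^{-h\sigma_3}$ tends to $I_2$ at infinity and satisfies
\begin{equation}\label{Xi}
\Xi_-=\Xi_+\begin{pmatrix}2e^{-F}&-e^{i\omega_j}\\ e^{-i\omega_j}&0\end{pmatrix}\quad\text{on }E_j .
\end{equation}

\subsection{The parametrix on $E$}

Let $M$ be holomorphic off $E$, equal to $I_2$ at infinity, $O(|z-c|^{-1/4})$ at each endpoint $c$, and have the jump \eqref{Xi} with $e^{-F}$ replaced by $0$. For $\omega=0$,
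\begin{equation}\label{M0}
M(z)=\gamma(z)^{-\sigma_2},\qquad\gamma(z)=\prod_j\Big(\frac{z-a_j}{z-b_j}\Big)^{1/4}.
\end{equation}
In general $M$ exists, and is given by \eqref{Mtheta}, whenever the theta function $\Theta(\omega)$ of the appendix does not vanish. Adding a constant to all the $\omega_j$ conjugates $\Xi$ and $M$ by the same diagonal matrix.

\begin{lemma}\label{lemM}
For $j<n$ one has $\displaystyle\frac1{4\pi}\oint_{\Gamma_j}\tr\big(\sigma_3M^{-1}M'\big)\dd z=\partial_{\omega_j}\ln\Theta(\omega)$.
\end{lemma}

\Proof We may take $\omega_n=0$. Let $z_0>b_n$. In the variable $1/(z_0-z)$, the matrix $M^{-1}(z_0)M(z)$ solves the same problem for the image of $E$. The differentials $\nu_k$ and their periods are unchanged by this M\"obius map, so \eqref{Mtheta} gives
\[
\big(M^{-1}(z_0)M(z)\big)_{11}=\frac12\Big(\frac{\gamma(z)}{\gamma(z_0)}+\frac{\gamma(z_0)}{\gamma(z)}\Big)\frac{\theta(0)\,\theta(A(z)-A(z_0)+v)}{\theta(v)\,\theta(A(z)-A(z_0))}.
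\]
Differentiate at $z=z_0$. As $\theta$ is even and $\det M=1$, we obtain $\tr(\sigma_3M^{-1}M')\dd z=2\sum_k\nu_k\,\partial_k\ln\theta(v)$. This extends analytically to $\C\setminus E$, and it remains to integrate over $\Gamma_j$. \qed

\subsection{The problem on a single interval}\label{single}

An affine map reduces one interval to $[-1,1]$. It preserves $\tau$, $F$ and $Q$, and multiplies $u$ by $(b-a)/2$. On $[-1,1]$ we use the variable $x$, with $\lambda=\tanh x$, so that $F=u[\phi]\sech x$. Let $L$ and $K=L(I+L)^{-1}$ be the convolution operators on $L^2(\R,\dd x)$ given by
\begin{equation}\label{LK}
L(x)=\frac1{2\pi\cosh(x/2)},\quad\widehat L(\xi)=\frac1{\cosh\pi\xi},\qquad
K(x)=\frac{x}{\pi^2\sinh x},\quad\widehat K(\xi)=\frac1{1+\cosh\pi\xi}.
\end{equation}
One has $0\le L\le1$ and $0\le K\le\frac12$. In trace norm,
\begin{equation}\label{tn}
\|L^{1/2}fL^{1/2}\|_1\le\frac1{2\pi}\|f\|_{L^1},\qquad\|K^{1/2}fK^{1/2}\|_1\le\frac1{\pi^2}\|f\|_{L^1}.
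\end{equation}
When $u(\pm1)>0$ we compare $F$ with
\[
F_0(x)=m\sqrt{u(1)u(-1)}\,\sech(x-x_0),\qquad e^{2x_0}=u(1)/u(-1),
\]
and we put $\eps_m=m^{-1}+\|e^{-F}-e^{-F_0}\|_{L^1(\dd x)}+\|e^{-F}\sech x\|_{L^1(\dd x)}$.

\begin{lemma}\label{lemeps}
If $u\geq0$ and $u(\pm1)>0$, then $e^{-F}-e^{-F_0}\to1_{\{u=0\}}e^{iF[g]}$ in $L^1(\dd x)$. Under {\rm(H)}, $\eps_m\to0$. If $u>0$ on $[-1,1]$, then $\eps_m=O(m^{1-2\alpha})$.
\end{lemma}

\Proof On a bounded set of $x$ use dominated convergence; both exponentials are exponentially small there if $u>0$. For large $|x|$, Lemma \ref{lemu}(a) gives
\[
|e^{-F}-e^{-F_0}|\le C\big(m\sech^{2\alpha}x+\sech x\big)e^{-cm\sech x},
\]
whose integral is $O(m^{1-2\alpha})$. The last term of $\eps_m$ tends to zero under (H), and is $O(m^{-1})$ if $u>0$. \qed

\begin{prop}\label{propone}
Let $n=1$, assume {\rm(H)} and $\tau(\phi)\ne0$. Then $\Xi M^{-1}=I_2+O(\eps_m)$ on compact subsets of $\C\setminus E$.
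\end{prop}

\Proof We may take $\omega=0$. Put $R=\Xi M^{-1}$. In each half-plane, $\chi-I_2\in H^2$, $M^{-1}-I_2\in H^3$ and $h$ is bounded. Also $R-I_2=O(1/z)$, so $R-I_2\in H^{6/5}$, and it is the Cauchy integral of its jump. With $\bs f=\Xi_+\bs e_1\in L^2$, \eqref{Xi} gives
\begin{equation}\label{R}
R(z)=I_2-\frac1{\pi i}\int_{-1}^1\frac{e^{-F(\mu)}\bs f(\mu)\,\bs e_2^TM_+^{-1}(\mu)}{\mu-z}\dd\mu .
\end{equation}
Take the upper boundary value and multiply on the right by $M_+(\lambda)\bs e_1$. For $\lambda=\tanh x$ and $\mu=\tanh y$,
\[
\big(M_+^{-1}(\mu)M_+(\lambda)\big)_{21}=-i\sinh\frac{x-y}2,\qquad\frac{\sqrt{\dd\lambda\,\dd\mu}}{\lambda-\mu}=\frac{\sqrt{\dd x\,\dd y}}{\sinh(x-y)} .
\]
After the unitary change of variables we therefore get $(I+Le^{-F})\bs f=M_+\bs e_1$.

Since $I+L^{1/2}e^{-F_0}L^{1/2}\geq I$, \eqref{tn} shows that $I+L^{1/2}e^{-F}L^{1/2}$ has a uniformly bounded inverse for large $m$. So does $I+e^{-F/2}Le^{-F/2}$, by the identity $(I+AB)^{-1}=I-A(I+BA)^{-1}B$. Hence $\|e^{-F/2}\bs f\|_2\le C\|e^{-F/2}M_+\|_2\le C'\eps_m^{1/2}$. Apply the Cauchy--Schwarz inequality in \eqref{R}. \qed

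\subsection{The last transformation: the matrix $\Upsilon$}\label{last}

Let $n$ be arbitrary, assume (H), and let $\eps_m$ now be the sum of the quantities attached to the $n$ local phases $\phi_j$. We embed the problem in a family with parameters $t\geq0$ and $\omega\in\C^n$. Translate $E_j$ by $jt$, carrying $D_j$, $\phi_j$, $F_j$ and $h_j$ along, and \emph{define} the phase on the translated set by \eqref{local}. The local data $F_j$ are then the same throughout the family.

\begin{prop}\label{propmany}
Suppose that either $t\ge0$ and $\omega=0$, or $t=0$ and $\omega$ lies in a fixed compact subset of $\{\Theta\neq0\}$. If $m$ is large and $\tau(\phi)$ and all the $\tau(\phi_j)$ are non-zero, then $\Xi=\Upsilon M$ on and outside $\Gamma$, where
\[
\Upsilon(z)=I_2+O(\eps_m/d),\qquad\Upsilon'(z)=O(\eps_m/d^2),\qquad d=\operatorname{dist}(z,E),
\]
uniformly in $(t,\omega)$.
\end{prop}

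\Proof Let $\Xi_j,M_j$ be the one-interval matrices for the data $(F_j,\omega_j)$. The products $\Xi\,\Xi_j^{-1}$ and $M_jM^{-1}$ have no jump on $E_j$ and are locally of class $H^1$, so they are holomorphic in $D_j$. Put $\Upsilon=\Xi M^{-1}$ outside the discs and $\Upsilon=\Xi\,\Xi_j^{-1}M_jM^{-1}$ in $D_j$. Its only jumps are
\[
\Upsilon_{\rm out}=\Upsilon_{\rm in}\cdot MM_j^{-1}\,\big(\Xi_jM_j^{-1}\big)\,M_jM^{-1}\quad\text{on }\Gamma_j .
\]
These are holomorphic and equal to $I_2+O(\eps_m)$ near $\Gamma_j$, by Proposition \ref{propone} and the explicit form of $M$. The norm of the Cauchy operator on $L^2(\Gamma)$ is bounded uniformly in $t$. The estimates follow from the Neumann series. \qed

\section{The determinant}

\subsection{An exact factorisation on one interval}

For bounded $\eta$ with $\eta-1\in L^1(\R)$, put
\[
Z[\eta]=\det\big[I+K^{1/2}(\eta-1)K^{1/2}\big].
\]
For $\eta\geq0$ the operator in brackets is at least $\frac12$, so $Z[\eta]$ is positive and increases with $\eta$.

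\begin{theorem}\label{exact}
For $E=[-1,1]$ and every complex $\phi\in C^\alpha(E)$,
\[
\det[I+V]=e^{-Q(\phi)}\,Z\big[e^{-F}\big].
\]
\end{theorem}

For instance, the sine kernel determinant on $[-1,1]$ equals $e^{-s^2/2}Z[e^{-2s\sech x}]$ for every $s$.

\Proof Both sides are continuous on $C^{\alpha'}$ for $\frac12<\alpha'<\alpha$. So we may assume that $\phi$ is a polynomial with $\hat\phi_0=0$.

\emph{Transplantation.} Put $s=e^x$, so that $\lambda=(s^2-1)/(s^2+1)$ and $\phi$ is an even rational function of $s\in\R$. With $\zeta=(s-i)/(s+i)$, let
\[
\phi_\pm=\frac12\sum_k\hat\phi_k\zeta^{\pm k},\qquad w_\pm=e^{i\phi_\pm}.
\]
Then $w=w_+w_-$ and $w_-(s)=w_+(-s)$, and $w_+^{\pm1}$ are bounded and holomorphic in the upper half-plane. By \eqref{cheb}, $w_-/w_+=e^{-F}$ for $s>0$.

Let $\Pi_\pm$ be the projections of $L^2(\R)$ onto the Hardy spaces $H^2_\pm$, and $S=\Pi_+-\Pi_-$. Let $S_0$ and $S_1$ act on $L^2(\R_+)$ with kernels $1/(\pi i(s'-s))$ and $1/(\pi i(s'+s))$. Identifying even and odd functions with their restrictions to $\R_+$, $S$ acts on even functions as $U=S_0-S_1$ and on odd ones as $U^{-1}=S_0+S_1$. We have
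\[
\frac{\sqrt{\dd\lambda\,\dd\mu}}{\lambda-\mu}=\frac{2\sqrt{ss'}\sqrt{\dd s\,\dd s'}}{s^2-s'^2},
\]
and conjugating a kernel by a function does not change its Fredholm series. Hence $\tau(\phi)=\det T$, where
\[
T=I+\tfrac12\big(wUw^{-1}-U\big).
\]
Here $T-I$ is trace class, because $[w,S]$ is.

\emph{Factorisation.} For even $f$ one has $Tf=w\Pi_+w^{-1}f+\Pi_-f$ on $\R_+$. The function
\[
y=\Pi_+w^{-1}f-w^{-1}\Pi_-f=\tfrac12\big(Sw^{-1}+w^{-1}S\big)f
\]
is odd. In $w_+y=w_+\Pi_+w^{-1}f-w_-^{-1}\Pi_-f$, the first term lies in $H^2_+$ and the second in $H^2_-$. Hence $Tf=w_-S(w_+y)$. Since $y$ is odd, on $\R_+$ we have
\[
S(w_+y)=(S_0w_++S_1w_-)y=U^{-1}\big[I+US_1(e^{-F}-1)\big]w_+y .
\]
Moreover $w_+y=w_-^{-1}UCf$, where $C=\frac12(I+U^{-1}wUw^{-1})$. Thus
\begin{equation}\label{three}
T=\Big(w_-U^{-1}\big[I+US_1(e^{-F}-1)\big]Uw_-^{-1}\Big)\cdot\big(w_-U^{-1}w_-^{-1}U\big)\cdot C .
\end{equation}

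\emph{The first factor.} In the variable $x$, $S_0$ and $S_1$ are convolutions with symbols $\tanh\pi\xi$ and $-i\sech\pi\xi$. So $US_1$ has the symbol $(1+i\sinh\pi\xi)^{-1}=\widehat K(\xi+i/2)$ and the kernel $e^{(x-y)/2}K(x-y)$. The operator $US_1(e^{-F}-1)$ is trace class, since the symbol and $e^{-F}-1$ are Schwartz functions. The factors $e^{(x-y)/2}$ cancel in its Fredholm series. So the first factor has determinant $Z[e^{-F}]$.

\emph{The other factors.} We use two identities for bounded operators \cite{Eh1}:
\[
\det(e^Xe^{-Y})=e^{\tr(X-Y)},\qquad\det(e^Xe^Ye^{-X-Y})=e^{\frac12\tr[X,Y]},
\]
valid when $X-Y$, respectively $[X,Y]$, is trace class. The operators $[S_0,\phi_-]$ and $S_1\phi_+-\phi_-S_1$ have finite rank, and $S_1(\phi_--\phi_+)=iS_1F$ is trace class. So $[U,\phi_-]$ is trace class, and the second factor has determinant $\exp\tr(i\phi_--iU^{-1}\phi_-U)$. This exponent is linear in $\phi$.

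Next, $\Pi_+$ is an isomorphism from the even functions onto $H^2_+$, and $\Pi_+C=\Pi_+w\Pi_+w^{-1}$. Let $X$ and $Y$ be the Toeplitz operators with symbols $i\phi_-$ and $i\phi_+$. The isomorphism turns multiplication by $i\phi$ into $X+Y+H$, where $H$ is a Hankel operator of finite rank, linear in $\phi$. Hence $C$ is similar to $e^Xe^Ye^{-X-Y-H}$. Since $\tr[X,Y]=-\frac14\sum k\hat\phi_k^2$, we get $\det C=e^{-Q(\phi)-\tr H}$.

So $\tau(\phi)=e^{-Q(\phi)+\ell(\phi)}Z[e^{-F}]$ with $\ell$ linear. To first order in $\phi$,
\[
\ln\tau=-\frac{\phi(1)-\phi(-1)}{2\pi},\qquad\ln Z=-\frac1{\pi^2}\int_\R F\,\dd x .
\]
Both equal $-\frac1\pi\sum_{k\text{ odd}}\hat\phi_k$. Therefore $\ell=0$. \qed

\begin{cor}\label{corone}
Let $E=[-1,1]$, $u\geq0$ and $u(\pm1)>0$. Then
\[
e^{Q(\phi)}\tau(\phi)=\frac{e^{c_0}}{(m/2)^{1/4}\big(u(1)u(-1)\big)^{1/8}}\Big\{\det\big[I+L^{1/2}1_{\{u=0\}}e^{iF[g]}L^{1/2}\big]+o(1)\Big\}.
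\]
Under {\rm(H)}, the expression in braces is $1+O(\eps_m)$.
\end{cor}

\Proof Since $Z$ is translation invariant, Theorem \ref{exact} and \eqref{dyson}, with $2s=m\sqrt{u(1)u(-1)}$, give $Z[e^{-F_0}]=e^{c_0}s^{-1/4}(1+O(m^{-1}))$. The operator $B_m=I+K^{1/2}(e^{-F_0}-1)K^{1/2}$ is at least $\frac12$ and tends strongly to $I-K$. Moreover
\[
Z[e^{-F}]/Z[e^{-F_0}]=\det\big[I+B_m^{-1}K^{1/2}(e^{-F}-e^{-F_0})K^{1/2}\big].
\]
Now use \eqref{tn}, Lemma \ref{lemeps} and $K(I-K)^{-1}=L$. \qed

\subsection{Differential identities for the determinant}

We return to $n$ intervals. The local phases $\phi_j$ are held fixed, and $\phi$ is defined by \eqref{local}. Let $\partial_j$ denote the derivative with respect to a translation of $E_j$.

\begin{lemma}\label{lemdiff}
Wherever $\tau(\phi)\neq0$,
\begin{align}
\partial_{\omega_j}\big(\ln\tau(\phi)+Q(\phi)\big)&=\frac1{4\pi}\oint_{\Gamma_j}\tr\big(\sigma_3\Xi^{-1}\Xi'\big)\dd z,\label{d1}\\
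\partial_j\big(\ln\tau(\phi)+Q(\phi)\big)&=\frac1{4\pi i}\oint_{\Gamma_j}\tr\big[(\Xi^{-1}\Xi')^2\big]\dd z.\label{d2}
\end{align}
\end{lemma}

The first identity is of the kind used in \cite{KKMST,GIK}. The second has the form of the Jimbo--Miwa--Ueno differential \cite{JMU}.

\Proof We use $\delta\ln\tau=\tr[(I+V)^{-1}\delta V]$. The variations below are contour integrals of finite rank operators, hence trace class. If $\delta\phi=\psi$ is holomorphic on the discs, then
\[
\delta V=-\frac1{4\pi}\oint_\Gamma\psi(z)\frac{\bs E_L^T(\lambda)\sigma_3\bs E_R(\mu)}{(\lambda-z)(\mu-z)}\dd z .
\]
By \eqref{key}, $\mathcal K(z,z)=-\chi^{-1}\chi'$. So
\begin{equation}\label{va}
\delta\ln\tau=\frac1{4\pi}\oint_\Gamma\psi\,\tr\big(\sigma_3\chi^{-1}\chi'\big)\dd z,\qquad
\chi^{-1}\chi'=e^{-h\sigma_3}\Xi^{-1}\Xi'e^{h\sigma_3}+h'\sigma_3 .
\end{equation}
The choice $\psi=1_{D_j}$ gives \eqref{d1}, since $h$ is single valued and $Q$ does not depend on $\omega$.

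Now translate $E_j$ together with the restriction of $\phi$ to it, and pull the operator back to $L^2(E)$. Then
\[
\delta V=-\frac{1_{E_j}(\lambda)-1_{E_j}(\mu)}{(\lambda-\mu)^2}\bs E_L^T(\lambda)\bs E_R(\mu)=-\oint_{\Gamma_j}\frac{\bs E_L^T(\lambda)\bs E_R(\mu)}{(\lambda-z)^2(\mu-z)}\frac{\dd z}{2\pi i}.
\]
By \eqref{key}, $\partial_{z'}\mathcal K|_{z'=z}=-\frac12\chi^{-1}\chi''$. Write $J=\tr(\sigma_3\Xi^{-1}\Xi')$. After an integration by parts, this variation contributes
\begin{equation}\label{vb}
\oint_{\Gamma_j}\tfrac12\tr\big[(\chi^{-1}\chi')^2\big]\frac{\dd z}{2\pi i}=\oint_{\Gamma_j}\Big(\tfrac12\tr\big[(\Xi^{-1}\Xi')^2\big]+h'J+h'^2\Big)\frac{\dd z}{2\pi i}.
\end{equation}
According to \eqref{local}, the phase also varies, by $\psi=2i(1_{D_j}h'-h_j')$. In \eqref{va} the term with $h_j'$ drops out on expanding $\Gamma$ to infinity. What is left is $-\oint_{\Gamma_j}h'(J+2h')\,\dd z/2\pi i$. When we add this to \eqref{vb}, $J$ cancels and $h'^2$ changes sign. Finally, by \eqref{hilb} and \eqref{Q},
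\[
\oint_{\Gamma_j}h'^2\frac{\dd z}{2\pi i}=\frac1{\pi^2}\sum_{k\neq j}\iint\frac{F_j(\lambda)F_k(\mu)}{(\lambda-\mu)^3}\dd\lambda\dd\mu=\partial_jQ(\phi).
\]
This proves \eqref{d2}. \qed

\subsection{Asymptotic behaviour of $\det[I+V]$}

Put
\[
C_E=\prod_{j<k}\left(\frac{(a_k-a_j)(b_k-b_j)}{(a_k-b_j)(b_k-a_j)}\right)^{1/8}.
\]

\begin{theorem}\label{main}
Let $p,g\in C^\alpha(E)$, with $p$ real and $\frac12<\alpha\le1$, and assume {\rm(H)}. Then, as $m\to+\infty$,
\begin{equation}\label{mainf}
\det[I+V]=e^{-Q(mp-ig)}\;C_E\prod_{j=1}^n\frac{e^{c_0}}{\big(\frac m4(b_j-a_j)\big)^{1/4}\big(u(a_j)u(b_j)\big)^{1/8}}
\left\{\frac{\Theta\big(\omega[mp-ig]\big)}{\Theta(0)}+o(1)\right\}.
\end{equation}
If $u>0$ on $E$, the remainder $o(1)$ is $O(m^{1-2\alpha})$. This is the case when $p$ is non-decreasing on every $E_j$ and non-constant on one of them.
\end{theorem}

For $n=1$ and Lipschitz data with $u>0$ we thus get the $O(m^{-1})$ remainder obtained in \cite{GIK} for holomorphic data. The arXiv version of \cite{GIK} has the opposite sign in front of $\frac18\ln(u(a)u(b))$. The sign in \eqref{mainf} is forced by the invariance under $(m,p)\mapsto(cm,p/c)$.

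\Proof By Corollary \ref{corone}, all the $\tau(\phi_j)$ are non-zero for large $m$. In the family of Section \ref{last}, set
\[
\mathcal W(t,\omega)=e^{Q(\phi)}\tau(\phi)\Big/\prod_je^{Q(\phi_j)}\tau(\phi_j).
\]
By Corollary \ref{corone} and Lemmas \ref{lemu} and \ref{lemeps}, it suffices to prove that
\begin{equation}\label{W}
\mathcal W(0,\omega)=C_E\,\Theta(\omega)/\Theta(0)+O(\eps_m)
\end{equation}
locally uniformly in $\omega\in\C^n$. Indeed, both sides are $2\pi$-periodic in each $\omega_j$, and $\omega[mp-ig]$ has a bounded imaginary part.

\emph{Separation of the intervals.} Take $\omega=0$, and let $t\to\infty$ at fixed $m$. The phase on $E_j$ tends to $\phi_j$ in $C^\alpha$, the off-diagonal blocks of $V$ tend to zero in Hilbert--Schmidt norm, and the cross terms in \eqref{Q} disappear. So $\mathcal W(t,0)\to1$.

Where $\mathcal W\neq0$, we apply \eqref{d2} with $\partial_t=\sum_jj\partial_j$. Since $\Xi=\Upsilon M$,
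\[
\tr\big[(\Xi^{-1}\Xi')^2\big]=\tr\big[(M^{-1}M')^2\big]+2\tr\big[\Upsilon^{-1}\Upsilon'M'M^{-1}\big]+\tr\big[(\Upsilon^{-1}\Upsilon')^2\big].
\]
By \eqref{M0}, the first term contributes
\[
\oint_{\Gamma_j}\frac1{16}\Big(\sum_k\frac1{z-a_k}-\frac1{z-b_k}\Big)^2\frac{\dd z}{2\pi i}=\partial_j\ln C_E .
\]
In the other two terms we increase the radius of $\Gamma_j$ by $t/2$. On the new circle $M'M^{-1}=O((1+t)^{-2})$, and $\Upsilon'=O(\eps_m(1+t)^{-2})$ by Proposition \ref{propmany}. Hence
\[
\partial_t\ln\big(\mathcal W(t,0)/C_{E}(t)\big)=O\big(\eps_m(1+t)^{-3}\big).
\]
This bound is integrable, and $\mathcal W$ is continuous and non-zero for large $t$. So $\mathcal W(t,0)$ never vanishes. As $C_E(t)\to1$, integration from $t=\infty$ gives $\mathcal W(0,0)=C_E(1+O(\eps_m))$.

\emph{Dependence on $\omega$.} Take $t=0$. Since $\mathcal W$ and $\Theta$ depend only on the differences of the $\omega_j$, we may set $\omega_n=0$. On compact subsets of $\{\Theta\neq0\}$, \eqref{d1}, Proposition \ref{propmany} and Lemma \ref{lemM} give
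\[
\partial_{\omega_j}\ln(\mathcal W/\Theta)=O(\eps_m)
\]
wherever $\mathcal W\neq0$. The set $\{\Theta\neq0\}$ is connected. Integrating along paths from $0$, on which $\mathcal W$ again cannot vanish, we obtain \eqref{W} locally uniformly on this set. Finally, $\mathcal W$ and $\Theta$ are entire in $\omega$, and every point is the centre of a complex disc whose boundary avoids the zeros of $\Theta$. The maximum principle extends \eqref{W} across these zeros. \qed

\subsection{The sine kernel on several intervals}

Let $P$ be the monic polynomial of degree $n$ with $\oint_{\Gamma_j}P\,\dd z/q=0$ for all $j$. Then $P/q=1+G_0z^{-2}+O(z^{-3})$ for a constant $G_0$. Let $\Omega\in\R^n$ satisfy $\Omega_{j+1}-\Omega_j=\int_{b_j}^{a_{j+1}}P\,\dd z/q$.

\begin{cor}\label{sine}
Let $K_s$ be the operator on $L^2(E)$ with kernel $\sin s(\lambda-\mu)/\pi(\lambda-\mu)$. For every $n$ and all endpoints, as $s\to+\infty$,
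\begin{multline*}
\ln\det[I-K_s]=-G_0s^2-\frac n4\ln s+\ln\frac{\Theta(2s\Omega)}{\Theta(0)}+\frac14\sum_{j<k}\ln\big[(a_k-a_j)(b_k-b_j)\big]\\
-\frac18\sum_j\ln\big|P(a_j)P(b_j)\big|+nc_0+O(s^{-1}).
\end{multline*}
\end{cor}

This is the formula proposed in \cite{FK}.

\Proof Take $p(\lambda)=\lambda$, $g=0$ and $m=2s$. Then $u>0$ by Lemma \ref{lemu}(c). The $h$-function of $p$ satisfies $h'=-\frac i2(1-P/q)$. This gives $\omega[p]=\Omega$ up to a common constant. Expanding $h$ at infinity gives $\int F[p]=\pi G_0$, so $Q(p)=G_0/4$ by \eqref{Q2}. Since $F[p]'=-iP/q_+$, at an endpoint $c$ of $E_j$ we have
\[
u(c)=2|P(c)|\,(b_j-a_j)^{-1/2}\prod_{c'\neq c}|c-c'|^{-1/2},
\]
where $c'$ runs over the other endpoints. Insert these values in \eqref{mainf}, with $\alpha=1$. One may take logarithms because $\Theta$ is positive and periodic on $\R^n$. \qed

\section{Arbitrary real phases on one interval}

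In this section $E=[-1,1]$ and $g$ is purely imaginary, so that $\phi$ is real.

\subsection{The extremal problem}

The following problem is of Lax--Levermore type \cite{LL}. The bound on $p_*'$ is an instance of the Lewy--Stampacchia inequality for obstacle problems.

\begin{lemma}\label{proj}
Let $p$ be Lipschitz. Among non-increasing Lipschitz functions $r$, the quantity $Q(p-r)$ has a minimiser $p_*$, unique up to a constant. It satisfies $|p_*'|\le\|p'\|_\infty$ and
\[
F[p-p_*]\geq0,\qquad Q(p-p_*,p_*)=0 .
\]
It is constant if and only if $u\geq0$.
\end{lemma}

\Proof First minimise over the functions with $r(-1)=0$ and $-\|p'\|_\infty\le r'\le0$, which form a compact set in $C^{3/4}$. Let $p_*$ be a minimiser and $W=F[p-p_*]$. By \eqref{Q2}, $p_*'=0$ almost everywhere on $\{W>0\}$, and $p_*'=-\|p'\|_\infty$ almost everywhere on $\{W<0\}$. So $p-p_*$ is non-decreasing on the components of $\{W<0\}$, and Lemma \ref{lemu}(b) gives $W\geq0$. Hence $4\pi Q(p-p_*,p_*)=\int W\dd p_*=0$. For any non-increasing Lipschitz $r$,
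\[
Q(p-r)=Q(p-p_*)+Q(p_*-r)-\frac1{2\pi}\int W\dd r\geq Q(p-p_*)+Q(p_*-r).
\]
This proves minimality and uniqueness. If $p_*$ is constant, then $F[p]=W\ge0$. Conversely, if $u\geq0$, then $Q(p-r)\geq Q(p)$ for all such $r$, by \eqref{Q2}. \qed

\subsection{A lower bound}

We write $Z$ as the partition function of a Coulomb gas and compare it with a transported circular unitary ensemble. For changes of variables of this kind in log-gases, see \cite{Sh}.

\begin{prop}\label{lower}
Let $r$ be non-increasing and Lipschitz, and $\mathcal N=(r(-1)-r(1))/2\pi$. Then, for some $m_*=m+O(1)$,
\[
\ln\tau(\phi)\geq-Q(\phi-m_*r)+m\mathcal N\ln2-o(m).
\]
\end{prop}

\Proof Put $N=\lfloor m\mathcal N\rfloor$ and $m_*=N/\mathcal N$. If $\mathcal N=0$, take $m_*=m$; the first step below, with $N=0$, then suffices.

\emph{The gas.} Let $1_\ell$ be the indicator function of $[-\ell,\ell]$, and $\mathcal G(x)=-\ln|\tanh(x/2)|$. By Cauchy's determinant formula,
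\[
Z_\ell[\eta]:=\det\big[I+L^{1/2}1_\ell\eta L^{1/2}\big]=\sum_{k\ge0}\frac1{k!}\int_{[-\ell,\ell]^k}e^{-\sum_{i\neq j}\mathcal G(x_i-x_j)}\prod_j\frac{\eta(x_j)\dd x_j}{2\pi}.
\]
As $\ell\to\infty$, $(I+L^{1/2}1_\ell L^{1/2})^{-1}$ tends strongly to $(I+L)^{-1}$. With \eqref{tn}, this gives $Z_\ell[\eta]/Z_\ell[1]\to Z[\eta]$.

Let $\beta(x)=\exp(-\cosh x/m)$. Insert $\eta=\beta e^{-F}+(1-\beta)e^{-F}$ in the series, expand, and keep the terms with exactly $N$ factors of the first kind. Fatou's lemma gives
\begin{equation}\label{gas}
Z[e^{-F}]\geq\frac1{N!}\int_{\R^N}e^{-\sum_{i\neq j}\mathcal G(x_i-x_j)}\,Z\big[(1-\beta)e^{-F-\Psi}\big]\prod_j\frac{\beta(x_j)e^{-F(x_j)}\dd x_j}{2\pi},
\end{equation}
where $\Psi(y)=2\sum_j\mathcal G(y-x_j)$. For $0\le\eta\le1$, \eqref{tn} and $K\le\frac12$ imply $\ln Z[\eta]\geq-\int(1-\eta)$. By monotonicity,
\begin{equation}\label{back}
\ln Z\big[(1-\beta)e^{-F-\Psi}\big]\geq-\mathcal B,\qquad\mathcal B=\int_\R\big\{\beta+(1-\beta)(|F|+\Psi)\big\}\dd y .
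\end{equation}
We note that $\int\beta$ and $m\int(1-\beta)\sech y$ are $O(\ln m)$, and that $|F|\le Cm\sech y$.

\emph{The trial ensemble.} The probability measure $\sigma=-\dd r/2\pi\mathcal N$ has a bounded density. Its quantile function $\Lambda:(0,1)\to(-1,1)$ therefore satisfies $\Lambda(t')-\Lambda(t)\geq c(t'-t)$ for $t'>t$. Put $X=\operatorname{artanh}\Lambda$, extend $\Lambda$ and $X$ periodically, and define
\[
\Delta(t,t')=-\mathcal G\big(X(t)-X(t')\big)-\ln|2\sin\pi(t-t')|,\qquad\Delta(t,t)=\ln\frac{X'(t)}{4\pi}.
\]
Both functions are integrable. Let $\mathbb E$ refer to the probability density $\frac1{N!}\prod_{i\neq j}|2\sin\pi(t_i-t_j)|$ on $[0,1]^N$. Its one-point function is $N$. Its two-point function is $N^2-N\mathcal F_N(t-t')$, where $\mathcal F_N(s)=\sin^2(\pi Ns)/(N\sin^2\pi s)$ is the Fej\'er kernel.

Since $X$ is increasing, $\int f\,\dd x\geq\int_0^1f(X)X'\,\dd t$ for $f\geq0$. Substitute $x_j=X(t_j)$ in \eqref{gas}, and use \eqref{back} and Jensen's inequality:
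\begin{equation}\label{jensen}
\ln Z[e^{-F}]\geq N\ln2+\mathbb E\Big[\sum_{i,j}\Delta(t_i,t_j)-\sum_jF(x_j)-\frac1m\sum_j\cosh x_j-\mathcal B\Big].
\end{equation}
In angular variables, $\mathcal G=2\sum_kk^{-1}\sin k\vartheta\sin k\vartheta'$. So \eqref{cheb} gives $F[r]=-2\mathcal N\int\mathcal G\,\dd\sigma$. It follows that $\mathbb E\Psi=-m_*F[r]=O(m\sech y)$, whence $\mathbb E\mathcal B=O(\ln m)$. The term with $\cosh x_j$ is $O(1)$, because $(1-\lambda^2)^{-1/2}$ is $\sigma$-integrable. By \eqref{Q2},
\[
N^2\iint\Delta=-m_*^2Q(r),\qquad-\mathbb E\sum_jF(x_j)=2m_*Q(\phi,r).
\]
Put $\rho(s)=\int_0^1\Delta(t,t+s)\dd t$. Theorem \ref{exact} and \eqref{jensen} now give
\[
\ln\tau(\phi)\geq-Q(\phi-m_*r)+N\ln2+N\Big(\rho(0)-\int_{-1/2}^{1/2}\mathcal F_N\rho\,\dd s\Big)-O(\ln m).
\]

\emph{The diagonal term.} It remains to show that $\rho$ is bounded above and that $\limsup_{s\to0}\rho(s)\le\rho(0)$. For $\lambda=\tanh x$ and $\mu=\tanh y$,
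\[
\Big|\tanh\frac{x-y}2\Big|\le|\tanh(x-y)|\le\frac{|\lambda-\mu|}{1-|\lambda|}.
\]
Hence
\[
\Delta(t,t+s)\le\ln\frac{|\Lambda(t+s)-\Lambda(t)|}{|2\sin\pi s|}-\ln\big(1-|\Lambda(t)|\big).
\]
The last term is integrable. The total variation of $\Lambda$ over a period is at most $4$, so the quotient has integral at most $1$ for $|s|\le\frac12$. The positive parts of $\Delta(\cdot,\cdot+s)$ are thus uniformly integrable. Since $\Delta(t,t+s)\to\Delta(t,t)$ almost everywhere, both claims follow, the second from Fatou's lemma. \qed

\subsection{Asymptotics of the determinant}

\begin{theorem}\label{general}
Let $E=[-1,1]$, let $p$ be any real Lipschitz function, and let $g\in C^\alpha(E)$ be purely imaginary. Then, with $p_*$ as in Lemma \ref{proj},
\[
\ln\det[I+V]=-m^2Q(p-p_*)-2mQ(p-p_*,-ig)+\frac{m\ln2}{2\pi}\big(p_*(-1)-p_*(1)\big)+o(m).
\]
\end{theorem}

\Proof The lower bound is Proposition \ref{lower} with $r=p_*$. Replacing $m_*$ by $m$ costs $O(1)$, because $Q(p-p_*,p_*)=0$.

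For the upper bound let $\psi=mp_*-ig$. By Lemma \ref{proj}, $F[\phi]\geq F[\psi]$. Theorem \ref{exact} and the monotonicity of $Z$ give
\[
\ln\tau(\phi)\le Q(\psi)-Q(\phi)+\ln\tau(\psi)=-m^2Q(p-p_*)-2mQ(p-p_*,-ig)+\ln\tau(\psi).
\]
The operator $V_\psi$ with phase $\psi$ is half the difference of two unitary conjugates of the finite Hilbert transform, so it is a self-adjoint contraction. On $(-1,1]$ one has $\ln(1+v)-v\le-(1-\ln2)v^2$. With $\mathcal N=(p_*(-1)-p_*(1))/2\pi$, we get
\[
\ln\tau(\psi)\le m\mathcal N-(1-\ln2)\tr V_\psi^2+O(1).
\]
In $\tr V_\psi^2=\iint V_\psi(\lambda,\mu)^2\dd\lambda\dd\mu$, substitute $\mu=\lambda+t/m$. By Fatou's lemma,
\[
\liminf_{m\to\infty}\frac1m\tr V_\psi^2\geq\int_{-1}^1\!\int_\R\frac{\sin^2(p_*'(\lambda)t/2)}{\pi^2t^2}\dd t\,\dd\lambda=\mathcal N .
\]
Thus $\ln\tau(\psi)\le m\mathcal N\ln2+o(m)$. \qed

We can now describe the exact range of validity of \eqref{mainf} on one interval.

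\begin{cor}\label{sharp}
Let $E=[-1,1]$, $g=0$ and $p\in C^\alpha(E)$. Then $m^{1/4}e^{m^2Q(p)}\det[I+V]$ tends to $+\infty$ unless $u\geq0$ and $u(\pm1)>0$. Formula \eqref{mainf} holds if and only if {\rm(H)} does.
\end{cor}

\Proof Suppose that $u<0$ on an open set. Choose a small non-constant, non-increasing Lipschitz $r$ with $r'$ supported there. Then $Q(p-r)<Q(p)$ by \eqref{Q2}, and Proposition \ref{lower} shows that the expression grows at least like $e^{cm^2}$.

Suppose next that $u\geq0$ and $u(1)u(-1)=0$. Replacing $p$ by $p+\delta\lambda$ replaces $u$ by $u+\delta$ and decreases $Z[e^{-F}]$. Apply Corollary \ref{corone} and let $\delta\downarrow0$.

In the remaining case, Corollary \ref{corone} gives \eqref{mainf} with the extra factor $\det[I+L^{1/2}1_{\{u=0\}}L^{1/2}]$. This equals one only if $\{u=0\}$ is a null set. \qed

As an example, take $p(\lambda)=\lambda+c(4\lambda^3-3\lambda)$, so that $u=1+c(4\lambda^2-1)$. Then $p'>0$ for $-\frac19<c<\frac13$. Formula \eqref{mainf} holds exactly for $-\frac13<c\le1$, and Theorem \ref{general} covers every real $c$.

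\appendix
\section{Theta functions}

For $k<n$, let $\nu_k=P_k(z)\dd z/q(z)$, with $\deg P_k\le n-2$, be normalised by $\oint_{\Gamma_j}\nu_k=\delta_{jk}$ for $j<n$. The period matrix
\[
B_{jk}=-2\sum_{l=j}^{n-1}\int_{b_l}^{a_{l+1}}\nu_k
\]
is symmetric, and $-iB$ is real and positive definite. We set
\[
\theta(v)=\sum_{k\in\mathbb Z^{n-1}}e^{i\pi k\cdot Bk+2\pi ik\cdot v},\qquad
\Theta(\omega)=\theta(v)\quad\text{with}\quad v_j=\frac{\omega_j-\omega_n}{2\pi},
\]
and $\Theta=1$ if $n=1$. By Poisson summation, $\Theta>0$ on $\R^n$.

Let $A(z)=\int_{a_n}^z\nu$, the path avoiding $E$, and let $\varsigma_1=1$, $\varsigma_2=-1$. We use the following known result \cite{DIZ}; see also \cite{KK}. If $\omega_n=0$ and $\theta(v)\neq0$, the unique solution of the problem for $M$ is
\begin{equation}\label{Mtheta}
M_{kl}(z)=\big(\gamma(z)^{-\sigma_2}\big)_{kl}\,\frac{\theta(0)}{\theta(v)}\,\frac{\theta\big(\varsigma_lA(z)-\varsigma_kA(\infty)+v\big)}{\theta\big(\varsigma_lA(z)-\varsigma_kA(\infty)\big)},
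\end{equation}
the zeros of the denominators being cancelled by those of the entries of $\gamma^{-\sigma_2}$. The signs in the jump can be checked from $\theta(v+B\bs e_j)=e^{-i\pi B_{jj}-2\pi iv_j}\theta(v)$ and from the relations, modulo $\mathbb Z^{n-1}$, $A_++A_-=B\bs e_j$ on $E_j$ for $j<n$ and $A_++A_-=0$ on $E_n$.

\end{document}
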